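# Co-degree threshold for transversal tight Hamilton cycles in uniform hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k\ge3$ and let $n$ be sufficiently large. We prove that any $n$ $k$-uniform hypergraphs on a common set of $n$ vertices, each with minimum co-degree at least $(n-k+2)/2$, admit a tight Hamilton cycle that takes exactly one edge from each of them. The bound is best possible. It removes the linear error term from a theorem of Cheng, Han, Wang, Wang, and Yang, and it answers a question of Gupta, Hamann, Müyesser, Parczyk, and Sgueglia. We also prove a stability theorem. Following Lu, Wang, and Yu, we encode the family as one $(k+1)$-uniform hypergraph, identify its extremal configurations, and handle all other cases with absorbing devices that exchange both vertices and colors.

## 1. Introduction

A *$k$-graph* $H$ on a vertex set $V$ is a family of $k$-subsets of $V$, called *edges*. Write $[m]=\{1,\dots,m\}$ and $S+v=S\cup\{v\}$. For a $(k-1)$-set $S$, let $N_H(S)=\{v:S+v\in H\}$. The *minimum co-degree* $\delta_{k-1}(H)$ is the least value of $|N_H(S)|$. A *window* of a linear or cyclic sequence consists of $k$ consecutive terms. A (tight) *Hamilton cycle* of $H$ is a cyclic ordering of $V$ whose windows are all edges. Put
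$$h(n,k)=\lceil (n-k+2)/2\rceil .$$
Katona and Kierstead [9] conjectured that every $n$-vertex $k$-graph with $\delta_{k-1}(H)\ge h(n,k)$ has a Hamilton cycle.

**Theorem 1.1** (Rödl, Ruciński, and Szemerédi [13, 14]). *Let $k\ge3$, $\gamma>0$, and $n$ be sufficiently large. Every $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\ge(1/2+\gamma)n$ has a Hamilton cycle. For $k=3$, it suffices that $\delta_2(H)\ge h(n,3)$.*

In 2026, Letzter, Lang, Ranganathan, and Sanhueza-Matamala announced a proof of the conjecture for all $k$ and large $n$ (see [15]).

The following construction from [9] shows that $h(n,k)$ cannot be lowered. Let $j=\lfloor k/2\rfloor$, and split $V$ into $A,B,\{z\}$ with $|A|=\lfloor (n-k-1)/2\rfloor+j$. Take all $k$-sets $e$ with $z\in e$ or $|e\cap A|\ne j$. The minimum co-degree is $h(n,k)-1$. In a Hamilton cycle, the windows avoiding $z$ would either all satisfy $|e\cap A|<j$ or all satisfy $|e\cap A|>j$. For large $n$, both options contradict $|A|=n/2+O(1)$.

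Let $F_1,\dots,F_n$ be $k$-graphs on a common $n$-set $V$. A *transversal Hamilton cycle* is a cyclic ordering of $V$ whose windows can be listed, in some order, as $e_1,\dots,e_n$ with $e_i\in F_i$. Joos and Kim [7] found the exact degree threshold for $k=2$. For $k\ge3$, Cheng, Han, Wang, Wang, and Yang [1] proved that co-degree $(1/2+\gamma)n$ suffices. Gupta, Hamann, Müyesser, Parczyk, and Sgueglia [6, Section 6] raised the question of an exact result for transversal tight Hamilton cycles. Our main theorem settles it for every $k\geq 3$.

**Theorem 1.2.** *Let $k\ge3$ and let $n$ be sufficiently large. If $F_1,\dots,F_n$ are $k$-graphs on a common $n$-set and $\delta_{k-1}(F_i)\ge h(n,k)$ for all $i\in[n]$, then they admit a transversal Hamilton cycle.*

Taking all $F_i$ equal shows that the bound is best possible. It also recovers the announced result above. Priority for that special case belongs to its authors; we have not seen their proof and do not use their result.

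The proof also gives a hypergraph counterpart of the stability theorem of Cheng and Staden [2].

**Theorem 1.3.** *For $k\ge3$ and $\varepsilon>0$ there is $\mu>0$ such that the following holds for large $n$. Suppose that $k$-graphs $F_1,\dots,F_n$ on an $n$-set $V$ satisfy $\delta_{k-1}(F_i)\ge(1/2-\mu)n$ and admit no transversal Hamilton cycle. Then $V$ has a partition $A,B$ with $\big||A|-|B|\big|\le\varepsilon n$ for which one of the following holds.*

*(i) For some integer $j$ with $|j-k/2|\le1$, at most $\varepsilon n^{k+1}$ pairs $(i,e)$ have $e\in F_i$ and $|e\cap A|=j$.*

*(ii) For some $c:[n]\to\{0,1\}$, at most $\varepsilon n^{k+1}$ pairs $(i,e)$ have $e\in F_i$ and $|e\cap A|\not\equiv c(i)\pmod 2$.*

We use the approach of Lu, Wang, and Yu [11] to rainbow perfect matchings. Index the family by a set $X$ of *colors* disjoint from $V$, and form the $(1,k)$-partite $(k+1)$-graph
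$$\mathcal F=\{(x,e):x\in X,\ e\in F_x\}.$$
We reserve the word *vertex* for elements of $V$. A *path* or *cycle* in $\mathcal F$ is a linear or cyclic sequence of distinct vertices, with distinct colors on its windows, such that each colored window is an edge of $\mathcal F$. Paths are *disjoint* if they share no vertex and no color. An *end* is a sequence of $k-1$ distinct vertices; the ends of a path are its first and last $k-1$ vertices.

**Observation.** The family has a transversal Hamilton cycle if and only if $\mathcal F$ has a *spanning cycle*, that is, a cycle using all of $X\cup V$.

From [11] we also take three further ideas: the extremal configuration that mixes odd and even colors, the use of a parity breaker, and the absorption of a color by exchanging it for another. Cycles bring two new difficulties. The hypergraph may be nearly disconnected, and on each side of a sparse cut a path may be forced to repeat a pattern of period $k$, which must close up after $n$ steps. Lemmas 4.5 and 4.6 resolve these difficulties.

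Section 2 describes the extremal configurations, and Section 3 proves a connecting lemma. Section 4 treats the extremal case. Section 5 constructs absorbing devices, which Section 6 applies to the remaining case. The theorems are deduced in Section 7.

## 2. Properties of extremal configurations

To avoid long hierarchies of constants, we work in an ultraproduct of counterexamples with $n\to\infty$, as in Elek and Szegedy [4]. Thus $k$ is fixed and $n$ is an infinite hyperinteger. Sets and families are internal unless they are defined in terms of the measure. Finite combinatorics, including greedy procedures with internal rules, applies to internal objects.

A *constant* is a standard real, $o(1)$ denotes an infinitesimal, and $O(\cdot)$ and $\Omega(\cdot)$ hide constants. Random elements are uniform and independent. The terms *null*, *almost every* (a.e.), *almost surely* (a.s.), and *positive probability* refer to Loeb measure. So an internal event has positive probability when its probability is $\Omega(1)$.

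We use the following standard facts.

- Fubini's theorem holds, and every measurable set differs from an internal set by a null set.
- An internal set covered by countably many internal sets is covered by finitely many of them.
- An estimate $o(1)$ or $\Omega(1)$ that holds for each member of an internal family holds uniformly.
- **(R)** If a function of finitely many independent variables is a.s. unchanged when any one variable is resampled, then it is a.s. constant.
- **(B)** Let $r,s$ be constants, and let $E\subseteq Y_1\times\dots\times Y_r$ have density $\Omega(1)$. Choose $s$ random elements from each $Y_i$. With positive probability, all $s^r$ resulting tuples lie in $E$. This follows from Hölder's inequality; compare Erdős [5].

Call $\mathcal F$ a *system* if $\Omega(n)=|X|\le n=|V|$ and $\delta_{k-1}(F_x)\ge(1/2-o(1))n$ for all $x$. It is *balanced* if $|X|=n$. We assume the exact condition
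$$\delta_{k-1}(F_x)\ge (n-k+2)/2\quad\text{for all }x\in X\tag{D}$$
only where we say so.

A *halving* is a partition $A,B$ of $V$ with $|A|=(1/2+o(1))n$. The *type* of a vertex set $S$ is $|S\cap A|$. For $Z\subseteq V$ with $|Z|\le k-1$, a type $t$ is *feasible* if some $k$-set of type $t$ contains $Z$. In that case, let $d_t(Z)$ be the probability that $e\in F_x$, where $x$ is a random color and $e\supseteq Z$ is a random $k$-set of type $t$.

We say that $t$ is *absent at $Z$* if $d_t(Z)=o(1)$, *present at $Z$* otherwise, and *full at $Z$* if $d_t(Z)=1-o(1)$. We omit "at $Z$" when $Z=\emptyset$. For a color $x$, let $d_t(x)$ be the proportion of $k$-sets of type $t$ that lie in $F_x$.

A *cut* is an absent type $j\in[k-1]$. Given a partition $X_0,X_1$ of $X$, a pair $(x,e)$ with $x\in X_i$ is *right* if $|e\cap A|\equiv i\pmod2$, and *wrong* otherwise. We call $\mathcal F$ a *parity system* if, for some halving and some $X_0,X_1$, almost all edges are right. By the degree condition, almost all right pairs are then edges. A system is *extremal* if it is a parity system or some halving has a cut.

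**Lemma 2.1.** *Let $t$ and $t+1$ be feasible for $Z$.*

*(i) We have $d_t(Z)+d_{t+1}(Z)\ge1-o(1)$, and likewise $d_t(x)+d_{t+1}(x)\ge1-o(1)$ for each color $x$.*

*(ii) Suppose both types are present at $Z$. Choose at random a $(k-1)$-set $S\supseteq Z$ of type $t$, vertices $a\in A$ and $b\in B$, and colors $x,y$. With positive probability, $S+a\in F_x$ and $S+b\in F_y$.*

**Proof.** For (i), average the degree condition over the sets $S$.

Suppose (ii) fails. By the degree condition, a.e. $S$ is of one of two kinds: either $N_{F_x}(S)=A$ for a.e. $x$, or $N_{F_x}(S)=B$ for a.e. $x$, up to null sets. Obtain $S'$ from $S$ by resampling one vertex of $S\setminus Z$ within its class. If $S$ and $S'$ are of different kinds, then a.s. one of them forces $S\cup S'\in F_x$ and the other forces $S\cup S'\notin F_x$. So they are a.s. of the same kind. By (R), the kind is a.s. constant. Then one of the two types is absent at $Z$, a contradiction. ∎

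**Lemma 2.2.** *Up to null sets and the order of its classes, at most one halving has an absent type.*

**Proof.** Two different halvings divide $V$ into four sets of positive measure. Hence every pair of types, one for each halving, is attained by a positive proportion of the $k$-sets. If both halvings had an absent type, then the first would have a full type by Lemma 2.1(i). Pairing it with an absent type of the second gives a contradiction. ∎

Let $G$ be the set of $v\in V^k$ whose coordinates form an edge of $F_x$ for $\Omega(n)$ colors $x$. This set is measurable and symmetric. Let $N_i(v)$ be the set of $u$ such that replacing $v_i$ by $u$ gives a point of $G$. It has measure at least $1/2$ for a.e. $v$.

A *box* of a halving is a product of $k$ factors, each equal to $A$ or $B$. It meets $G$ in a null set exactly when its type is absent. The next lemma shows that only absent types obstruct connectivity.

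**Lemma 2.3.** *Let $f_1,\dots,f_k:V^k\to\{0,1\}$ be measurable, with $f_i$ independent of the $i$th coordinate. Suppose $f_1=\dots=f_k$ a.e. on $G$. Then either all $f_i$ are a.e. equal to one constant, or some halving has an absent type and each $f_i$ is a.e. constant on each of its boxes.*

**Proof.** Call $v$ *split* if the values $f_i(v)$ are not all equal. If the split points form a null set, then the first alternative holds by (R). So assume they do not.

Fix all coordinates except $i$ and $l$, obtaining a *plane*. On it, $G$ induces a symmetric graph $\Gamma$ with degrees at least $1/2$. Moreover, $f_l$ becomes a function $\phi(v_i)$ and $f_i$ becomes a function $\psi(v_l)$. In a.e. plane, if one of $\phi,\psi$ takes a value with positive measure, then the other takes it with measure at least $1/2$.

So either $\phi$ and $\psi$ are the same constant, or both take each value with measure $1/2$ and
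$$\Gamma=\{(u,w):\phi(u)=\psi(w)\}\quad\text{a.e.}$$
In the second case, call the plane *divided*. Since $\Gamma$ is symmetric, $\phi$ and $\psi$ then define the same unordered halving.

For a.e. split $v$, whenever $f_i(v)\ne f_l(v)$, the $(i,l)$-plane through $v$ is divided, and $N_i(v),N_l(v)$ are classes of its halving. These pairs $\{i,l\}$ form a connected graph on $[k]$. Hence all $N_i(v)$ are classes of a single halving $\pi(v)$.

Now replace $v_i$ by a random $u\notin N_i(v)$. The new point a.s. lies outside $\Gamma$ in a divided plane, so it is split. Since $N_i$ is unchanged, so is $\pi$. Doing this for $i=1,\dots,k$ in turn shows that, for a.e. split $v$, the set $\Sigma$ of split points $w$ with $\pi(w)=\pi(v)$ has measure at least $2^{-k}$.

Fix such a $v$, and let $A,B$ represent $\pi(v)$. Almost every $w\in\Sigma$ lies outside $G$, so by Fubini's theorem $V\setminus N_i(w)$ is the class containing $w_i$. Thus $\Sigma$ is invariant under resampling a coordinate within its class. By (R), it contains almost all of some box, and the type of this box is absent.

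By Lemma 2.2, a.e. split point has the halving $\{A,B\}$, and hence so does a.e. divided plane. Therefore each $f_i$ is a.s. unchanged when a coordinate is resampled within its class. Now apply (R). ∎

## 3. Connecting paths

Fix a system and a halving. If some halving has an absent type, we take that one. Let $I=[p,q]$ be a maximal interval of present types, with $p<q$.

Appending $k$ random vertices to an end, with random colors on the windows, gives a path with probability at least $2^{-k}-o(1)$. Call an end *good* if, on each of its two sides, this gives with probability at least $2^{-k-1}$ a path whose outermost window has type in $I$.

The outermost window is uniformly random, so it is a.s. not an edge of an absent type. Consequently, if there is no cut, then $I$ consists of all present types and every end is good. In general, a.e. end with type in $[p-1,q]$ is good. Indeed, for a random end every window is random, and consecutive windows differ in type by at most one.

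**Lemma 3.1.** *There are constants $\xi>0$ and $\ell$ with the following property. For any disjoint good ends $\mathbf u,\mathbf w$ and any residue $s$, there is $m\le\ell$ with $m\equiv s\pmod k$ such that $\mathbf u z_1\dots z_m\mathbf w$, with random vertices $z_i$ and random colors, is a path with probability at least $\xi$.*

**Proof.** Index the coordinates of $V^k$ by $\mathbb Z_k$, and put $\mathbf u$ at positions $1,\dots,k-1$. For finite $m\ge k-1$, put random vertices at positions $k,\dots,m$, put $v_{m+1},\dots,v_{m+k-1}$ at the next $k-1$ positions, and color randomly. Set $f_i(v)=1$ if this gives a path with positive probability for some $m\equiv i\pmod k$, and set $f_i(v)=0$ otherwise.

The function $f_i$ is measurable and independent of $v_i$. Extending paths by one vertex and applying Fubini's theorem gives $f_i\le f_{i+1}$ a.e. on $G$. The indices are cyclic, so equality holds. By Lemmas 2.2 and 2.3, each $f_i$ is a.e. constant on boxes.

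On a box of present type, all $f_i$ have the same value. Two boxes that differ only in factor $i$ have the same value of $f_i$. Since $p<q$, such changes connect all boxes with type in $I$. Since $\mathbf u$ is good, the common value on these boxes is $1$.

Since $\mathbf w$ is good, the sequences $y_1\dots y_k$ of type in $I$ for which all windows of $y_1\dots y_k\mathbf w$ lie in $G$ have positive measure. For a.e. such sequence, $y_2\dots y_k$ can be reached from $\mathbf u$ with a length in any prescribed residue class. By countable additivity, one length works for a set of positive measure.

Thus each triple $(\mathbf u,\mathbf w,s)$ has a finite $m\equiv s$ with positive success probability. The triples form an internal set, so $\ell$ and $\xi$ can be chosen uniformly. ∎

We say that a set $Y\subseteq X\cup V$ *connects* if, for all such $\mathbf u,\mathbf w,s$, there is a path as in Lemma 3.1 whose colors and new vertices lie in $Y$. The next lemma provides a reservoir in the sense of [13].

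**Lemma 3.2.** *There is a constant $\eta>0$ such that the following holds for every $D\subseteq X\cup V$ with $|D|\le\eta n$.*

*(i) The complement of $D$ connects.*

*(ii) Let $0<\gamma<\eta$ be a constant. Choose a random set $R$ of $\lceil\gamma n\rceil$ vertices and $\lceil\gamma n\rceil$ colors outside $D$. Almost surely, $R\setminus D'$ connects for every $D'$ with $|D'|\le\eta\gamma n$.*

**Proof.** Lemma 3.1 involves at most $2\ell+k$ random elements. For small $\eta$, they meet $D$ with probability at most $\xi/2$, which proves (i).

By the bounded differences inequality and a union bound, a.s. at least a proportion $\xi/4$ of the choices inside $R$ succeed for every triple. At most a proportion $(2\ell+k)\eta<\xi/4$ of the choices inside $R$ meet $D'$. ∎

## 4. Hypergraphs close to extremal configurations

In this section, $\mathcal F$ is a balanced extremal system. A parity system in which $X_0$ or $X_1$ is null has a cut, because $[k-1]$ contains integers of both parities. So there are two situations.

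- In the *mixed case*, $\mathcal F$ is a parity system with $|X_0|,|X_1|=\Omega(n)$. The color classes are $X_0,X_1$, and a window of type $t$ *calls for* the class $X_i$ with $i\equiv t\pmod 2$. The right pairs are called *expected*.
- In the *cut case*, there is a cut. The only color class is $X$, and every window calls for it. A pair $(x,e)$ is *expected* if the type of $e$ is full.

Once the classes are fixed, choose a positive $\theta=o(1)$ such that at most $\theta^2n^{k+1}$ expected pairs are missing from $\mathcal F$. A vertex or color is *bad* if it lies in more than $\theta n^k$ of these missing pairs. An end is *generic* if each of its nonempty subsets $Y$ lies in at most $\theta n^{k+1-|Y|}$ of them. Both notions are internal. There are $o(n)$ bad elements, and a.e. end is generic.

We complete our cycles using the local lemma in the framework of Lu and Székely [12].

**Lemma 4.1** (Kamčev, Sudakov, and Volec [8, Lemma 2.1 and Theorem 2.2]). *Take independent random bijections $P_i\to Q_i$, where all the sets are disjoint. Consider a family of events, each prescribing the images of some elements. Two events intersect if they involve a common element of some $P_i$ or $Q_i$. Suppose each event has probability at most $1/4$, and the probabilities of the events intersecting it sum to at most $1/4$. Then some outcome avoids all the events.*

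A *labeling* assigns $A$ or $B$ to positions. An occupied position carries the class of its vertex, and the type of a window is its number of labels $A$. For every labeling of a cycle,
$$k\cdot\#\{\text{labels }A\}=\text{the sum of the types of the windows}.\tag{1}$$

**Lemma 4.2.** *Place $o(n)$ disjoint paths on a cycle of $n$ positions, separated by gaps of length at least $k$, and label the remaining positions. Call a position or window free if it is not contained in one of the paths. Suppose that:*

*(a) the paths contain all bad elements;*

*(b) in each vertex class and each color class, the number of unused elements is $\Omega(n)$ and equals the number of free positions or windows calling for that class;*

*(c) every free window is a.s. an edge when its free positions and its color are filled randomly from the appropriate classes.*

*Then $\mathcal F$ has a spanning cycle.*

**Proof.** Assign the unused elements by random bijections, one for each class. For each free window, and each way of filling and coloring it that gives a non-edge, take the corresponding event. By (b) and (c), the events of any one window have total probability $o(1)$. Each position lies in $k$ windows.

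Now consider the events involving a given unused element $z$. The $o(n)$ free windows that meet a path contribute $O(1/n)$ each. Every other window produces only expected pairs, by (c). Since $z$ is not bad, such a window contributes $O(\theta/n)$. The total is $o(1)$, so Lemma 4.1 applies. ∎

Condition (c) holds whenever the paths have generic ends and the free windows produce only expected pairs.

**Lemma 4.3.** *In the mixed case, (D) implies that $\mathcal F$ has a spanning cycle.*

**Proof.** Move a color to the other class if fewer than $1/5$ of all pairs containing it are right edges. Then do the same for vertices. Only $o(n)$ elements move, and afterwards every element lies in $\Omega(n^k)$ right edges.

We first find a parity breaker. Choose a random sequence $T$ of $k-2$ vertices, random $a\in A$ and $b\in B$, and a random color $x$ for which $(x,T+a+b)$ is wrong. Almost surely this pair is a non-edge, and the ends $aT$ and $bT$ are generic.

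The neighborhoods of $T+a$ and $T+b$ in $F_x$ then lie in a common set of $n-k$ vertices. By (D), they share a vertex $v$. Extend $Tv$ by $k-1$ random vertices with random colors. We obtain paths $aTv\cdots$ and $bTv\cdots$ with generic ends that differ only in their first vertex. Exactly one of them has an odd number of wrong windows. We use that path if $k|A|\not\equiv|X_1|\pmod2$, and otherwise we use neither.

By (B), applied to right edges of one type, each bad vertex lies in the middle of a short path with only right windows and generic ends. Each bad color also lies in such a path. In both cases the other elements of the path can avoid any given null set. So we can greedily cover all remaining bad elements by disjoint paths of this kind.

Place all our paths in an interval of length $o(n)$, with the gaps labeled $B$. By Lemma 4.2, it remains to extend the labeling so that it has $|A|$ labels $A$ and $m$ windows of odd type. Here $m$ is the number of unused colors of $X_1$ plus the number of odd windows in the paths. We have $m=|X_1|+o(n)$. Modulo 2, $m-|X_1|$ is the number of wrong windows, so $m\equiv k|A|\pmod2$.

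Let $\varepsilon>0$ be a small constant, and reserve a run of about $10k\varepsilon n$ labels $B$. As $k\ge3$, each parity contains a type below $k/2$ and a type above $k/2$. Fill the rest with four stretches of period $k$ having these types. Choose their lengths so that we lack $a'=2\varepsilon n+o(n)$ labels $A$ and $m'=3\varepsilon n+o(n)$ odd windows. By (1), $m'\equiv ka'\pmod2$.

Inside the reserved run, an isolated block $A$, $AA$, or $ABA$ changes the two counts by $(1,k)$, $(2,2)$, or $(2,4)$, respectively. Use one block $A$ if $a'$ is odd. The remaining deficits $a'',m''$ are both even. They are removed by $a''-m''/2$ blocks $AA$ and $(m''-a'')/2$ blocks $ABA$. These numbers are positive, and the blocks fit in the run. ∎

We now turn to the cut case. Let $j$ be a cut, so that $j-1$ and $j+1$ are full. Let $\lambda_i(v)$ be the probability that $S+v\in F_x$, for a random color $x$ and a random $(k-1)$-set $S$ of type $i$. By Lemma 2.1,
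$$\lambda_i(v)+\lambda_{i+1}(v)\ge1-o(1)\qquad(0\le i\le k-2).\tag{2}$$

The halving *adapted to $j$* is given by $A_j=\{v:\lambda_j(v)\ge1/2\}$ and $B_j=V\setminus A_j$. It differs from $A,B$ by a null set, and we use it whenever we discuss the cut $j$. By (2), it has the following properties.

- The type $j$ is present at $\{v\}$ exactly when $\lambda_{j-1}(v)$ and $\lambda_j(v)$ are both $\Omega(1)$.
- The type $j+1$ is present at each vertex of $A_j$, and $j-1$ is present at each vertex of $B_j$.
- If $j\le k-2$, then $j+1$ is present at every vertex.

A *core* for $j$ is one of two things. It is either a minimal set $Z$, with $|Z|\le k-1$, at which $j$ is present, or an edge $(x,Z)$ of type $j$ such that $j$ is absent at every proper subset of $Z$. We distinguish three kinds of cores.

- A *bridge* is a single vertex, or a pair with one vertex in each class.
- An *idle set* has $|Z|\ge2$, and either $Z\subseteq A_j$ with $j+1$ absent at $Z$, or $Z\subseteq B_j$ with $j-1$ absent at $Z$.
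- Every other core is a *switch*. A switch has two vertices in a common class.

The cut is *flexible* if, for every finite set of vertices and every set of $o(n)$ colors, some switch avoids both sets.

A *word* is a set $L\subseteq\mathbb Z_k$. A labeling of integer positions *follows* $L$ if position $i$ has label $A$ exactly when $i\bmod k\in L$. We use the following labelings of $\mathbb Z$, called *moves*. Each follows one word on the far left and one on the far right.

- **Crossings.** Let $\alpha<\beta<\alpha+k$ have residues outside $L$. Starting from $L$, relabel $\alpha,\alpha+k,\dots$ and $\beta,\beta+k,\dots$ by $A$. This *$(\alpha,\beta)$-crossing* leads from $L$ to $L\cup\{\alpha,\beta\}$. Its windows of type $|L|+1$ are those containing both $\beta-k$, labeled $B$, and $\alpha$, labeled $A$. Earlier windows have type $|L|$, and later ones have type $|L|+2$. The crossing is *short* if $\beta=\alpha+1$. Mirror images give downward crossings.
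- **Shifts.** A *left shift* moves one element of $L$ to the preceding residue, which must be vacant. All windows have type $|L|$, except for one of type $|L|+1$ whose first and last labels are $A$. A *right shift* moves an element the other way. Its exceptional window has type $|L|-1$, with first and last labels $B$.
- **Bumps.** A *bump* follows $L$, except that one label $B$ is changed to $A$.

A *piece* from $L$ to $L'$ is a path on consecutive positions whose ends are generic and follow $L$ and $L'$, where $|L|$ and $|L'|$ are full types. Moves and pieces may be translated by multiples of $k$.

A core *realizes* a move if its vertices can be put at positions with matching labels so that filling the rest of a long finite interval at random gives a piece with positive probability. A core with a color keeps that color on its window. The other elements of such a piece can avoid any given null set.

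We shall use the following observation.

$(*)$ *Place a set $Z$, with $|Z|\le k-1$, at positions with matching labels. Consider finitely many consecutive windows containing these positions. Suppose their types are present at $Z$ and change at most once. After random filling and coloring, all these windows are edges with positive probability.*

Indeed, two consecutive windows have the same type exactly when the position dropped and the position added have the same label. So $(*)$ follows from (B), applied to the configurations of Lemma 2.1(ii) if the type changes.

**Lemma 4.4.** *A bridge realizes every crossing between words of sizes $j-1$ and $j+1$, and a switch realizes every short one. A switch with two vertices in $A_j$ realizes every left shift of a word of size $j-1$. A switch with two vertices in $B_j$ realizes every right shift of a word of size $j+1$.*

**Proof.** We place $Z$ so that it lies in every window of type $j$. A window not containing all of $Z$ has type $j\pm1$. This type is full at the part of $Z$ in the window, by minimality and Lemma 2.1(i). So only the windows containing $Z$ need attention. By reflection, it suffices to consider upward crossings.

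If $Z$ is a bridge with two vertices, put them at $\beta-k$ and $\alpha$, and apply $(*)$.

If $Z\subseteq A_j$, put one of its vertices at $\alpha$. In the case of a switch, put the other vertices in the unique window of type $j$. The windows containing $Z$ have type $j$ and then type $j+1$. Both types are present at $Z$, so $(*)$ applies. The case $Z\subseteq B_j$ is symmetric, with one vertex at $\beta-k$.

There remain the shifts, and the short crossings with a switch that meets both classes. In each case there is one window of type $j$. We can place $Z$ inside it so as to occupy its first and last positions. Then no other window contains $Z$, and this window is an edge with positive probability. ∎

The next lemma is the only other place where (D) is used. Its point is that idle sets destroy at least as much co-degree as they create.

**Lemma 4.5.** *Assume (D).*

*(i) A cut $j$ that is not flexible has two disjoint bridges.*

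*(ii) If $j$ and $j+2$ are cuts and neither is flexible, then there are four pairwise disjoint bridges, two for each cut.*

**Proof.** Put $j'=j$ in (i) and $j'=j+2$ in (ii). If one of the cuts has arbitrarily many disjoint bridges, then (i) is trivial and (ii) follows from (i). So we may assume that a finite set $W\subseteq V$ and a set $D$ of $o(n)$ colors together meet all bridges and switches for $j$ and $j'$. Put
$$W^*=W\cup(A_j\triangle A_{j'}),\qquad A'=A_j\setminus W^*,\qquad B'=B_j\setminus W^*.$$

Every core in $A'\cup B'$ that avoids $D$ is idle. By Lemma 2.1(i), a cut is full at each of its idle sets. Hence the idle sets for $j$ in $A'\cup B'$ are exactly the minimal subsets with $d_j\ge1/2$, and they form an internal family. The same holds for $j'$. Call a subset of $A'\cup B'$ *clean* if it contains no idle set for either cut.

**Claim 1.** *A clean set $Y$ of at most $k$ vertices a.s. remains clean when finitely many random vertices of $A'$ and $B'$ are added.*

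Otherwise some $Y'\subseteq Y$, together with random vertices, is idle with positive probability. By averaging, $j$ or $j'$ is present at $Y'$. So $Y'$ contains a core, a contradiction.

Let $S^+$ and $S^-$ be random clean $(k-1)$-sets of types $j'$ and $j-1$. Let $x\in X\setminus D$ be random, and write $N^\pm=N_{F_x}(S^\pm)$. The expectations below are exact hyperrational numbers.

**Claim 2.** $\mathbb E|N^+\cap A'|+\mathbb E|N^-\cap A'|\le|A'|-j'$.

Let $\mathcal Z$ be the family of idle sets for $j'$ inside $A'$. Every idle set for $j$ inside $A'$ contains a member of $\mathcal Z$. Indeed, if $j'=j+2$, then $j+1$ is absent at such a set, and so $j'$ is full at it. In particular, proper subsets of members of $\mathcal Z$ are clean.

Writing $(t)_r=t(t-1)\cdots(t-r+1)$, define
$$g(t)=\sum_{Z\in\mathcal Z}|Z|\,\frac{(t)_{|Z|-1}}{|A'|^{|Z|-1}}.$$
For a random $(k-1)$-set $S\subseteq A'\cup B'$ of type $t$, the expected number of pairs $(v,Z)$ with $v\in Z\in\mathcal Z$ and $Z\setminus\{v\}\subseteq S$ is $(1+o(1))g(t)$. By Claim 1, $S$ is a.s. clean.

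If $v\in N^-\cap A'$, then $S^-+v$ is an edge of type $j$, so it contains an idle set for $j$. That set contains $v$, because $S^-$ is clean. Hence it lies in $A'$ and contains some $Z\in\mathcal Z$, again with $v\in Z$. Thus
$$\mathbb E|N^-\cap A'|\le(1+o(1))g(j-1).$$

Next fix $v\in Z\in\mathcal Z$, take a random $S$ of type $j'$, and condition on $Z\setminus\{v\}\subseteq S$. Almost surely $v\notin S$ and $S+v\notin F_x$, since $j'+1$ is absent at $Z$. Apply Claim 1 to each $Z\setminus\{u\}$ with $u\in Z$. It shows that a.s. every idle subset of $S+v$ contains $Z$. In that event, $S$ is clean and $Z$ is the only member of $\mathcal Z$ in $S+v$. Summing over $(v,Z)$ gives
$$\mathbb E|A'\setminus(S^+\cup N^+)|\ge(1-o(1))g(j').$$

All members of $\mathcal Z$ have size at least two, so $g(j')\ge(1+1/k)g(j-1)$. This factor absorbs both multiplicative errors, and Claim 2 follows.

Exchanging the roles of the two classes gives
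$$\mathbb E|N^+\cap B'|+\mathbb E|N^-\cap B'|\le|B'|-(k-j).$$
By (D), $|N^+|+|N^-|\ge n-k+2$. Therefore
$$\sum_{w\in W^*}\big(\mathbb P(w\in N^+)+\mathbb P(w\in N^-)-1\big)\ge2+j'-j.\tag{3}$$
The term for $w$ is at most $1$ and equals $\lambda_{j'}(w)+\lambda_{j-1}(w)-1+o(1)$.

Suppose $w\in W^*\setminus W$. Then $j'=j+2$, and $w$ is a bridge for neither cut. By (2), each of $(\lambda_{j-1},\lambda_j)$ and $(\lambda_{j+1},\lambda_{j+2})$ at $w$ is $(0,1)$ or $(1,0)$, up to $o(1)$. The two pairs differ, since $w\in A_j\triangle A_{j'}$. Also, (2) excludes $\lambda_j(w)+\lambda_{j+1}(w)=o(1)$. So the four values are $0,1,1,0$ up to $o(1)$, and the term for $w$ is negative.

As $W$ is finite, (3) gives at least $2+j'-j$ vertices $w$ for which $\lambda_{j-1}(w)$ and $\lambda_{j'}(w)$ are both $\Omega(1)$. This proves (i).

In (ii), each of these four vertices is a bridge for $j$ or for $j+2$, by (2). Applying the argument to each cut separately gives at least two one-vertex bridges for each cut. Hall's theorem now yields two disjoint pairs. ∎

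A labeling of positions $1,\dots,n$ that starts by following $L$ closes up periodically if it finishes by following the translate $L+n$. The next lemma provides this translation, together with control of parity.

**Lemma 4.6.** *Let $j\le k/2$ be a cut that is flexible or has two given disjoint bridges. There are words $L,U_0,U_1$ of sizes $j-1,j+1,j+1$ with the following properties.*

*(i) The words $U_0$ and $U_1$ differ by one shift. If $j+1=k/2$, then $U_0$ omits two adjacent residues.*

*(ii) For each $h\in\{0,1\}$, there is a finite sequence of moves from $L$ to $U_h$, called the entry. There is also one from $U_0$ to $L+n$, called the exit.*

*(iii) The entry has two versions on the same interval, whose numbers of labels $A$ differ by exactly one.*

*For either version, the moves of the entry and exit are realized by disjoint cores. These are the two given bridges, or switches avoiding the bad colors and any prescribed finite set.*

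**Proof.** *Case 1: two bridges are given.* Form $L$ from complete cosets of the subgroup $\langle n\rangle$ of $\mathbb Z_k$, together with at most one progression of difference $n$ in a further coset. Then $L+n\subseteq M:=L\cup\{\rho\}$ for some $\rho\notin L$.

If $M$ omits two adjacent residues, add one of them to obtain $U_0$ and the other to obtain $U_1$. These two words are distinct and intersect, so at most one of them alternates around $\mathbb Z_k$. Name them so that $U_0$ does not alternate. This gives (i).

Otherwise $j=k/2$ and $M$ alternates. Take $U_0=L\cup\{\rho-1,\rho\}$ and $U_1=L\cup\{\rho-1,\rho+1\}$.

In both situations, $L\subseteq U_0\cap U_1$ and $L+n\subseteq U_0$. So the entry and the exit can each be a single crossing. For (iii), the $(\alpha,\beta)$-crossing and the $(\beta,\alpha+k)$-crossing differ only at position $\alpha$.

*Case 2: the cut is flexible.* For one fixed class, switches with two vertices in that class can avoid any finite vertex set and any $o(n)$ colors. Otherwise the union of two obstructing sets would contradict flexibility. By Lemma 4.4, we may use all short crossings, and all shifts in one direction on words of size $t$. Here $t=j-1$ or $t=j+1$, and $0<t<k$.

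Such shifts lead from any word of size $t$ to any other: gather the elements into an interval, rotate the interval, and spread it out. Take
$$L=[j-1],\qquad U_0=[j+1],\qquad U_1=[j]\cup\{j+2\}.$$
If $t=j-1$, then $j\ge2$. We enter through $U_h\setminus\{1,2\}$ and exit through $U_0\setminus\{1,2\}$. If $t=j+1$, we enter through $U_0$ and exit through $U_0+n$.

For (iii), insert a loop of exactly $k$ shifts at whichever of the intervals $L,U_0$ has size $t$. Move the leading element $k-t$ steps, and then move each of the $t$ elements one step. This restores the word. It changes the sum of the window types by $\pm k$, so by (1) it changes the number of labels $A$ by $\pm1$. ∎

We can now prove the main result of this section.

**Lemma 4.7.** *Let $\mathcal F$ be a balanced system with a cut, and let $j$ be a cut nearest to $k/2$. If (D) holds or $|j-k/2|>1$, then $\mathcal F$ has a spanning cycle.*

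**Proof.** By exchanging the classes, we may assume $j\le k/2$, so $j\le k-2$. Let $A,B$ be adapted to $j$.

We first explain how to cover the bad elements. Let $U_0,U_1$ be words of size $j+1$ that differ by one shift. By $(*)$, every vertex lies in a piece that follows $U_0$ throughout. So does every color $x$ with $d_{j+1}(x)\ge1/3$.

Call the other bad colors *awkward*, and let $h$ be their number modulo 2. By Lemma 2.1(i), an awkward color has $d_j(x),d_{j+2}(x)\ge1/2$. So it can color the exceptional window of a shift from $U_0$ to $U_1$, or of a shift from $U_1$ to $U_0$.

The *middle section* starts at $U_h$ and makes one such shift for each awkward color, arriving at $U_0$. It then follows $U_0$ long enough to hold one piece for every other bad element. Its length is $o(n)$. Its windows have type $j+1$, except for some whose types alternate between $j$ and $j+2$.

All these pieces have bounded length, and their other elements can avoid any null set. They can therefore be chosen greedily and disjointly. Throughout, we allot to each move an interval of constant length that holds its piece and $k$ further positions on each side.

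*Case 1: $j\ge k/2-1$.* Here (D) holds. Take $L,U_0,U_1$ from Lemmas 4.5 and 4.6. Define an *extra section* from $U_0$ to $U_0$ as follows.

(a) If $j+1>k/2$, it is empty.

(b) If $j+1=k/2$ and $j+2$ is present, it consists of $b=\big\lceil\,||A|-n/2|+\sqrt n\,\big\rceil=o(n)$ bumps. Pieces for them exist by $(*)$.

(c) If $j+1=k/2$ and $j+2$ is absent, then $j+2$ is a cut. The section consists of a short crossing from $U_0$ to a word $U_2$ of size $j+3$, followed by a short crossing back.

In (c), Lemma 4.5 lets us choose the cores for the two cuts disjointly and without bad colors. The two extra pieces are constructed with the halving adapted to $j+2$. Their ends are random, so they are also pieces for $A,B$. We fix these two pieces now, avoiding the other cores, and label their vertices according to $A,B$.

On positions $1,\dots,n$, arrange a stretch following $L$, the entry, the middle section, the extra section, and the exit. Initially, let the first stretch contain all the spare positions, up to $O(1)$. There are then $((j-1)/k+o(1))n<|A|-1$ labels $A$.

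Transfer the spare positions, $k$ at a time, to a stretch following $U_0$. In (c), continue by transferring them to the stretch following $U_2$. Each transfer raises the number of labels $A$ by two. The final number is $((j+1)/k+o(1))n$ in (a), is $n/2+b+O(1)$ in (b) by (1), and is $((j+3)/k+o(1))n$ in (c). In each case it exceeds $|A|+1$.

Hence, at some stage, one of the two versions of the entry gives exactly $|A|$ labels $A$. Realize its moves and those of the exit. Then cover the bad elements not yet used, and realize the bumps. The pieces use $o(n)$ elements, so Lemma 4.2 applies.

*Case 2: $j<k/2-1$.* Put $p=j+1$, so $2\le p<k/2$. Let $I=[p,q]$ be the maximal interval of present types starting at $p$. By the choice of $j$, we have $q\ge k-p$. So $q'=\min\{q,k-1\}$ exceeds $k/2$.

Take any $U_0,U_1$ as above. Choose the following objects disjointly:

- the pieces of the middle section;
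- $\lceil\sqrt n\rceil$ bump pieces for $U_0$;
- generic good ends $\mathbf u,\mathbf w$ that follow $U_0$ and $U_h+n$, respectively, when put at positions $1,\dots,k-1$.

Let $R$ be a set avoiding them, given by Lemma 3.2(ii) for a small constant $\gamma$. Let $m$ be a constant that is large in terms of $\ell,\eta,\gamma$. For $S\subseteq V$, put
$$\operatorname{ex}(S)=|S\cap A|-p|S|/k.$$

We grow a path $P$ from $\mathbf u$ as long as $\operatorname{ex}(V\setminus V(P))\ge\sqrt n/2$. At each step, we find a path on $km$ vertices among the unused elements outside $R$. It must have good ends and follow a word with size in $[q',q]$. We attach it to $P$ through $R$, which is possible because $m$ is large.

We check that each step can be made. We have
$$(q'-p)|V(P)|/k-\gamma n-O(1)\le\operatorname{ex}(V(P))\le\operatorname{ex}(V).$$
Hence
$$|V(P)|\le(\sigma+2k\gamma)n,\qquad\text{where }\sigma=\frac{k/2-p}{q'-p}<1.$$
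At least a proportion $p/k$ of $V\setminus V(P)$ lies in $A$. Also, $P$ uses at most $(1-q'/k+\gamma)n+O(1)$ vertices of $B$. So for small $\gamma$, each of $A,B,X$ has $\Omega(n)$ available elements.

If $q<k$, then $q$ is full, and the required path exists. If $q=k$, then $p\ge2$ gives $\sigma<1/2$. Thus every $(k-1)$-subset of $A$ has $\Omega(n)$ available neighbors in every color. It follows that the available edges of type $k-1$ or of type $k$ have positive density. Now (B) gives the required path.

Each step changes the excess by $O(1)$. When the process stops, join $P$ to $\mathbf w$ through $R$. Choose the residue of the connection so that $P$ becomes a piece from $U_0$ to $U_h+n$. We then have $\operatorname{ex}(V\setminus V(P))=\sqrt n/2+O(1)$.

On positions $1,\dots,n$, arrange the middle section, a long stretch following $U_0$, and $P$, followed by $O(1)$ positions that follow $U_h+n$. By summing window types, the number of labels $A$ outside $P$ is $p|V\setminus V(P)|/k+O(1)$. So we lack $\sqrt n/2+O(1)$ such labels. Insert exactly the missing number of bump pieces in the long stretch, and apply Lemma 4.2. ∎

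## 5. Absorbing devices

The *link* of a color $x$ is $F_x$. The link of a vertex $v$ is $\{(x,S):S+v\in F_x\}$. Each link has density at least $1/2-o(1)$.

Two vertices, or two colors, are *similar* if their links intersect in positive measure. Otherwise their links are complementary up to a null set. They are *exchangeable* if the elements similar to both have positive measure. This is a form of the reachability of Lo and Markström [10].

**Lemma 5.1.** *If $\mathcal F$ is not extremal, then there is $X'\subseteq X$ with $|X'|=\Omega(n)$ whose subsystem $\mathcal F'$ is not extremal. Moreover, $X'$ can be chosen so that any two vertices, and any two colors, are exchangeable in $\mathcal F'$.*

**Proof.** If any two colors are exchangeable, take $X'=X$. Otherwise, let $G_0,G_1$ be the complements of the links of two colors that are not exchangeable. Almost every $F_x$ agrees with $G_0$ or $G_1$ up to a null set.

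By Markov's inequality, we may delete $o(n)$ colors and split the others into internal sets $X_0,X_1$ so that $|F_x\triangle G_i|=o(n^k)$ for all $x\in X_i$. Say $|X_0|=\Omega(n)$. If $X_1$ is null, take $X'=X_0$. If $X_1$ is not null and $G_0\cap G_1$ has positive measure, take $X'=X_0\cup X_1$. In these two cases only $o(n)$ colors are lost, so $\mathcal F'$ is not extremal.

In the remaining case, $G_0$ and $G_1$ are complementary, and we take $X'=X_0$. Suppose $\mathcal F'$ is extremal. Its colors have essentially equal links, so it has a cut. By Lemma 2.1(i), if a type is absent from $G_i$, then the neighboring types are full in $G_i$, and hence absent from $G_{1-i}$. Iterating shows that $\mathcal F$ is a parity system, a contradiction.

In each of these three cases, all colors of $X'$ are pairwise similar, and hence exchangeable.

Finally, suppose vertices $u,v$ are not exchangeable in $\mathcal F'$. Up to a null set, $V$ splits into a set $A$ of vertices whose links complement that of $u$, and a set $B$ of vertices whose links complement that of $v$. For a.e. $(x,S)$ in the link of $u$, the set $N_{F_x}(S)$ is essentially contained in $B$. For a.e. $(x,S)$ in the link of $v$, it is essentially contained in $A$.

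Hence $A,B$ is a halving, the two links are complementary, and a.e. neighborhood equals $A$ or $B$ up to a null set. Therefore $\mathbf 1_{F_x}(e)+|e\cap A|$ is a.s. unchanged modulo 2 when one vertex of $e$ is resampled. By (R), $\mathcal F'$ is a parity system, a contradiction. ∎

**Absorbing device.** A *device* is a family of disjoint paths in $\mathcal F'$, consisting of one path on $2k$ vertices, $2k$ paths on $2k-1$ vertices, and $2k$ single edges. Let $S$ consist of $k$ vertices and $k$ colors of $X'$. A device disjoint from $S$ is *$S$-absorbing* if there are disjoint paths with the same ends that use exactly the elements of the device and of $S$.

**Lemma 5.2.** *There is a constant $\zeta>0$ such that, for every such $S$, a random choice of vertices and colors forms an $S$-absorbing device with probability at least $\zeta$.*

**Proof.** Write $S=\{v_1,\dots,v_k,x_1,\dots,x_k\}$. By (B), choose a complete $(k+1)$-partite subgraph of $\mathcal F'$ with vertex parts $\{a_i,u_i,b_i\}$ for $i\in[k]$, and with a color part of size $2k+1$.

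Color the path $Q=a_1\dots a_kb_1\dots b_k$ with $k+1$ of these colors, and call the other colors $y_1,\dots,y_k$. The path $Q$ can take in all $u_i$ and $y_i$, by becoming $a_1\dots a_ku_1\dots u_kb_1\dots b_k$.

For each of the $2k$ pairs $(s,t)=(v_i,u_i)$ or $(x_i,y_i)$, choose $z$ similar to both $s$ and $t$. Choose a path through $z$ in which $s$ can replace $z$, and a path through $t$ in which $z$ can replace $t$. For colors, these paths are single edges. For vertices, apply (B) to the common link. This gives a path on $2k-1$ vertices with the vertex to be replaced in the middle.

Making all the replacements uses $S$ and releases all $u_i$ and $y_i$, which $Q$ then takes in. Each choice succeeds with positive probability, and the chosen elements are a.s. distinct. Fubini's theorem gives positive probability overall. The bound is uniform because the sets $S$ form an internal family. ∎

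**Lemma 5.3.** *There is a constant $C$ such that, for every sufficiently small constant $\gamma>0$, the system $\mathcal F'$ has a path $P_0$ on at most $C\gamma n$ vertices with the following property. Let $S$ be disjoint from $P_0$ and consist of $km$ vertices and $km$ colors of $X'$, where $m\le\gamma^2n$. Then some path with the same ends as $P_0$ uses exactly the elements of $P_0$ and $S$.*

**Proof.** Make $\lceil\gamma n\rceil$ independent random choices as in Lemma 5.2. By the Chernoff bound, a.s. every set of $k$ vertices and $k$ colors is absorbed by at least $\zeta\gamma n/2$ of them. With probability at least $1/2$, only $O(\gamma^2n)$ choices meet another one.

Delete those choices, and also those that are not devices. For small $\gamma$, every set retains more than $\gamma^2n$ absorbing devices. Since $\mathcal F'$ has no cut, all ends are good. So Lemma 3.2(i) joins the paths of the remaining devices into one path $P_0$. To absorb $S$, split it into $m$ sets and use a different device for each. ∎

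## 6. Hypergraphs not close to extremal configurations

We need an almost spanning family of paths. As in [1], we apply weak regularity to $\mathcal F$. The matching in the reduced hypergraph comes from the argument of [11, Lemma 6.1].

**Lemma 6.1.** *Let $\mathcal F$ be a balanced system. Let $V^*\subseteq V$ and $X^*\subseteq X$ have sizes at least $0.99n$ that differ by $O(1)$. For every constant $\beta>0$, there are at most $\beta n$ disjoint paths in $X^*\cup V^*$ that cover all but at most $\beta n$ of its vertices and all but at most $\beta n$ of its colors.*

**Proof.** Let $\varepsilon>0$ be small in terms of $\beta$ and $k$. A tuple of sets is *$\varepsilon$-regular* if its edge density changes by at most $\varepsilon$ on passing to subsets of relative size at least $\varepsilon$.

The weak regularity lemma [3] gives a constant $t\ge1/\varepsilon$ and partitions of all but $\varepsilon n$ elements of $V^*$ and of $X^*$. After refining, there are $kt$ vertex clusters of a common size $r$ and $t$ color clusters of size $kr$. All but a proportion $\varepsilon$ of the tuples of one color cluster and $k$ vertex clusters are $\varepsilon$-regular.

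The *reduced hypergraph* consists of the regular tuples of density at least $0.01$. Every neighborhood contains at least $0.48|V^*|$ vertices of $V^*$. So all but a proportion $O(\sqrt\varepsilon)$ of the tuples of one color cluster and $k-1$ vertex clusters have degree at least $0.4kt>t$.

Let $M$ be a maximum matching in the reduced hypergraph, and suppose $|M|<(1-\beta/4)t$. Among the uncovered clusters, choose $k$ disjoint tuples of degree more than $t$. All their neighbors are covered by $M$. Hence some edge of $M$ accounts for more than $k$ of these incidences. Then two different tuples are adjacent to two different clusters of that edge. This enlarges $M$, a contradiction.

Let $m$ be a large constant. In each tuple of $M$, use regularity and (B) to remove complete $(k+1)$-partite subgraphs with vertex parts of size $m$ and a color part of size $km$. Continue until less than a proportion $\varepsilon$ of each cluster remains. Each subgraph contains a path through all its vertices and all but $k-1$ of its colors. These paths have the required properties. ∎

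**Lemma 6.2.** *Every balanced system that is not extremal has a spanning cycle.*

**Proof.** Take $X'$ from Lemma 5.1, and take $P_0$ from Lemma 5.3 with $\gamma$ small. Apply Lemma 3.2(ii) to $\mathcal F'$ with parameter $\gamma^3$, obtaining a set $R$ disjoint from $P_0$. By the Chernoff bound, we may also assume that every $N_{F_x}(S)$ with $x\in X$ contains at least a third of the vertices of $R$.

Apply Lemma 6.1 with $\beta=\gamma^4$ to the elements outside $P_0$ and $R$. At most $\gamma^4n$ of these colors remain unused. Use all of them on one further path, built greedily on vertices of $R$.

Now join all the paths, including $P_0$, into a cycle through $R$. This is possible because we use only $O(\gamma^4n)\le\eta\gamma^3n$ elements of $R$. Choose the residue of the last connection so that the number of uncovered vertices is divisible by $k$.

A cycle uses equally many vertices and colors, so equally many of each are uncovered. All uncovered colors lie in $R$, and hence in $X'$. Thus $P_0$ absorbs the uncovered elements. ∎

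## 7. Concluding remarks

**Proof of Theorem 1.2.** Suppose there are counterexamples with arbitrarily large $n$. Their ultraproduct is a balanced system that satisfies (D) and has no spanning cycle. By Lemma 6.2, it is extremal. This contradicts Lemma 4.3 or Lemma 4.7. ∎

**Proof of Theorem 1.3.** Suppose the theorem fails for some $\varepsilon$. Take counterexamples with $\mu\to0$ and $n\to\infty$. Their ultraproduct is a balanced system with no spanning cycle. By Lemmas 6.2 and 4.7, it is a parity system or has a cut $j$ with $|j-k/2|\le1$. By Łoś's theorem, one of the counterexamples satisfies (i) or (ii), a contradiction. ∎

Our argument gives no explicit bound on how large $n$ must be. For graphs, the theorem of Joos and Kim holds for all $n\ge3$, and it would be interesting to know the smallest $n$ from which Theorem 1.2 holds. One may also ask for the exact co-degree that suffices when the order of the colors along the cycle is prescribed.
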